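\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\sE{{\mathcal E}} \def\sF{{\mathcal F}} \def\sH{{\mathcal H}}
\def\bR{{\mathbb R}} \def\bZ{{\mathbb Z}} \def\bP{{\mathbb P}}
\def\bE{{\mathbb E}} \def\bG{{\mathbb G}}
\def\Cap{\operatorname{Cap}} \def\osc{\operatorname*{osc}}
\def\eps{\varepsilon}

\begin{document}
\title{Unique continuation, resistance bounds and conformal dimension:
planar graphs and the Sierpi\'nski carpet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the strong unique continuation property for the Laplacian on the
Sierpi\'nski carpet. In particular, the carpet has no localized eigenfunctions.
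This follows from a doubling inequality for harmonic functions on planar graphs
that satisfy a volume growth condition, a Poincar\'e inequality, a capacity upper
bound and the combinatorial $Q$-Loewner property. We also show that on such a graph
the harmonic functions of growth order at most $N$ form a space of dimension
comparable to $N^{Q-1}$. For the carpet graph, $Q$ is the Ahlfors regular conformal
dimension of the carpet.
\end{abstract}

\section{Introduction}

\subsection{Statement of the main results}
Let $G$ be an infinite, connected, locally finite graph with vertex set $V$, graph
distance $d$ and balls $B(x,r)=\{y:d(x,y)\le r\}$. Each edge $\{x,y\}$ carries a
conductance $\mu(x,y)=\mu(y,x)>0$, and $\mu(x,y)=0$ for all other pairs. For
$F\subset V$ put $\mu(x,F)=\sum_{y\in F}\mu(x,y)$, $\mu_x=\mu(x,V)$ and
$\mu(F)=\sum_{x\in F}\mu_x$. For $p>1$ let
\[
\sE_p(f;U)=\sum_{\{x,y\}\subset U}|f(x)-f(y)|^p\mu(x,y),\qquad \sE_p(f)=\sE_p(f;V),
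\]
and $\Cap_p(E,F)=\inf\{\sE_p(f):f|_E=1,\ f|_F=0\}$. We use the following four
standard conditions, in which $x\in V$, $r\ge1$ and $f\in\bR^V$ are arbitrary,
$B=B(x,r)$, and $f_B$ is the $\mu$-mean of $f$ on $B$:
\begin{gather}
\mu(x,y)\ge p_0\,\mu_x\quad\text{for every edge }\{x,y\},\tag*{$(p_0)$}\\
C^{-1}r^{d_f}\le\mu(B)\le Cr^{d_f},\tag*{$(\mathrm V(d_f))$}\\
\sum_{y\in B}(f(y)-f_B)^2\mu_y\le Cr^{d_w}\sE_2(f;B(x,2r)),\tag*{$(\mathrm{PI}(d_w))$}\\
\Cap_2(B,B(x,2r)^c)\le Cr^{d_f-d_w}.\tag*{$(\Cap(d_w)_\le)$}
\end{gather}
Murugan \cite{Mur} showed that they imply two-sided sub-Gaussian heat kernel
estimates when $d_f<1+d_w$. Eriksson-Bique \cite{EB} has since removed this
restriction, which settles the resistance conjecture.

Heat kernel estimates give lower bounds for \emph{positive} solutions. They do not
say how small a solution that changes sign can be. We answer this question for planar
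graphs under one more resistance bound, the combinatorial Loewner property of Bourdon
and Kleiner \cite{BK}. For $Q>1$, we say that $(\mathrm{CLP}(Q))$ holds if
\begin{itemize}
\item $\Cap_Q(B(x,r),B(x,2r)^c)\le C$ for all $x\in V$ and $r\ge1$, and
\item for each $b\ge1$ there is $c_b>0$ such that $\Cap_Q(E,F)\ge c_b$ whenever
$r\ge 1$ and $E,F$ are connected sets of diameter at least $r$ in a ball of radius $br$.
\end{itemize}
All five conditions are stable under bounded perturbations of the conductances.

Let $Lu(x)=\sum_y\mu(x,y)(u(x)-u(y))$. A function $u\in\bR^V$ is \emph{harmonic} in
$U$ if $Lu=0$ on $U$. Its \emph{nodal domains} are the connected components of
$\{u>0\}$ and of $\{u<0\}$. Given $o\in V$ we write
\[
M(r)=\max_{B(o,r)}|u|,
\]
and we let $\sH^N$ be the space of functions harmonic in $V$ with $M(r)=O(r^N)$ as
$r\to\infty$.

\begin{theorem}\label{t:main}
Let $(G,\mu)$ be a planar weighted graph that satisfies $(p_0)$, $(\mathrm V(d_f))$,
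$(\mathrm{PI}(d_w))$, $(\Cap(d_w)_\le)$ and $(\mathrm{CLP}(Q))$, where $d_f<1+d_w$.
There are $A,C>2$, depending only on the constants in these conditions, with the
following properties. In {\rm(a)} and {\rm(b)}, $u$ is harmonic in $B(o,Ar)$,
$N\ge1$, and $0<M(Ar)\le e^NM(r)$.
\begin{enumerate}[\rm(a)]
\item $M(2s)\le e^{CN}M(s)$ for all $s$ with $CN^C\le s\le r$.
\item If $r\ge CN^C$, then at most $CN^{Q-1}$ nodal domains of $u$ meet $B(o,r)$.
\item $C^{-1}N^{Q-1}\le\dim\sH^N\le CN^{Q-1}$ for all $N\ge1$.
\end{enumerate}
\end{theorem}

The threshold for $s$ in (a) does not depend on $r$, so it disappears in a scaling
limit. Let $K\subset[0,1]^2$ be the standard Sierpi\'nski carpet, with open Euclidean
balls $B_K(x,r)$ and normalized Hausdorff measure $\nu$. Let $(\sE,\sF)$ be the
Dirichlet form of its Brownian motion \cite{BB89,BBKT}, with generator $\Delta$,
walk dimension $d_w$ and energy measures $\Gamma(u,u)$. Functions in $\sF$ are
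continuous. Given a bounded measurable $q:K\to\bR$ and an open set $U\subset K$, we
call $u$ a solution of $\Delta u=qu$ in $U$ if $u$ is locally in $\sF$ on $U$ and
$\sE(u,\phi)+\int qu\phi\,d\nu=0$ for all $\phi\in\sF$ with compact support in $U$.

\begin{theorem}\label{t:carpet}
Let $Q$ be the Ahlfors regular conformal dimension of $K$. There are $A,C,c>0$ such
that the following holds. Let $0<r\le c(1+\|q\|_\infty)^{-1/d_w}$ and $N\ge1$, and let
$u$ solve $\Delta u=qu$ in $B_K(x,Ar)$ with
$0<\sup_{B_K(x,Ar)}|u|\le e^N\sup_{B_K(x,r)}|u|$. Then
\begin{equation}\label{e:cdoub}
\sup_{B_K(x,2s)}|u|\le e^{CN}\sup_{B_K(x,s)}|u|\qquad\text{for all }0<s\le r,
\end{equation}
and at most $CN^{Q-1}$ nodal domains of $u$ meet $B_K(x,r)$. Consequently, for every
connected open set $U\subset K$:
\begin{enumerate}[\rm(a)]
\item \emph{(Strong unique continuation)} If $\Delta u=qu$ in $U$, and some $x\in U$
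satisfies $\sup_{B_K(x,s)}|u|=O(s^n)$ as $s\to0$ for every $n$, then $u\equiv0$ in $U$.
In particular, no eigenfunction of $\Delta$ vanishes on a non-empty open set.
\item If $u$ is harmonic and non-constant in $U$, then $\Gamma(u,u)$ has full support
in $U$ and is locally doubling.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(a)]
\item To our knowledge, it was not known whether a non-zero harmonic function or an
eigenfunction on the carpet can vanish on an open set. The support of the energy
measures of harmonic functions plays a role in the work of Kajino and Murugan
\cite{KM} on conformal walk dimension.

\item Planarity and heat kernel estimates alone are not enough. The Sierpi\'nski
gasket has localized eigenfunctions \cite{FS,BKi}, and a harmonic function on it can
be zero on one side of a junction and antisymmetric on the other. Without planarity,
unique continuation fails already for uniformly elliptic operators in $\bR^3$
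\cite{Mil}.

\item For elliptic operators with measurable coefficients in $\bR^2$, strong unique
continuation is proved with quasiconformal mappings, following Bers and Nirenberg; see
\cite{Ale}. The relation between growth and sign changes in $\bR^2$ is discussed in
\cite{NPS}. For $\bZ^d$ and for periodic planar graphs see \cite{GM,BLMS,BCG}. We use
neither a complex structure nor periodicity. Theorem \ref{t:main}(a) contains a three
ball inequality with the kind of error term that is unavoidable on lattices: for some
$a>0$,
\[
M(r)\le CM(r/2)^aM(Ar)^{1-a}+Ce^{-r^a}M(Ar).
\]

\item The study of $\dim\sH^N$ goes back to a conjecture of Yau. Colding and Minicozzi
\cite{CM} proved the bound $CN^{n-1}$ on $n$-manifolds of non-negative Ricci curvature.
Theorem \ref{t:main}(c) shows that on the carpet graph the role of $n$ is played by
the conformal dimension. This is strictly smaller than $d_f=\log8/\log3$ \cite{KL},
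and numerically about $1.80$ \cite{Kwa}. So the conformal dimension, which is a
critical exponent for non-linear energies, is determined by the linear Laplacian.
The exponent in Theorem \ref{t:main}(b) is also sharp (Remark \ref{r:sharp}).

\item If $d_f=d_w$, then $(\mathrm{CLP}(2))$ follows from the other hypotheses by
\cite[Proposition 3.2]{Mur}. For the Loewner property and Poincar\'e inequalities on
further carpets, see \cite{AE,Mur26}.
\end{enumerate}
\end{remark}

\subsection{Outline of the proof}
The starting point is the observation in \cite{Mur} that the maximum principle
produces `tentacles', and that these are not negligible when $d_f<1+d_w$.
Section \ref{s:pre} records what this gives for positive solutions.

Theorem \ref{t:main} is proved in Section \ref{s:proof}. Suppose that $u$ is extremely
small near a path $F$, while $u\ge1$ on a tentacle $E$. Put
\[
N_k=k^{1/(Q-1)}.
\]
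The lower bound in $(\mathrm{CLP}(Q))$ gives $k$ disjoint tubes from $F$ to $E$,
each of which is crossed in about $N_k$ applications of the Harnack inequality
(Proposition \ref{p:tubes}). By planarity there is no cancellation in Fomin's formula
for the determinant of the currents through these tubes. We can therefore apply
voltages less than $1$ along $E$ that produce currents of alternating signs and of size
$e^{-CN_k}$ along $F$. Adding this perturbation to $u$ does not change its sign on $E$,
and it creates of the order of $k$ nodal domains at $F$ (Proposition \ref{p:pert}).
At most one of them contains $E$, and the others have to escape.

The upper bound in $(\mathrm{CLP}(Q))$ forces one of $k$ escaping nodal domains to grow
by $A^{cN_k}$ when the radius is multiplied by $A$ (Lemma \ref{l:growth}). For large
$A$ this outweighs the loss $e^{-CN_k}$, and so $u$ is large on the larger ball.
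It is essential that both estimates involve the same power of $k$.
In Section \ref{s:carpet} we pass to the carpet.

\section{Preliminaries}\label{s:pre}
In Sections \ref{s:pre} and \ref{s:proof} the hypotheses of Theorem \ref{t:main} are
in force, and $C,c>0$ denote constants that may change from line to line. Degrees are
bounded, and the conductances of edges lie in $[c,C]$. By volume counting, a subset of
a ball of radius $bs$ whose points are more than $s$ apart has at most $C(b)$ elements.
We write
\[
U^s=\{x:d(x,U)\le s\},\qquad \zeta=d_f-d_w,\qquad Q'=Q/(Q-1).
\]
Statements involving $p$ refer to both of the cases $(p,\zeta_p)=(2,\zeta)$ and
$(p,\zeta_p)=(Q,0)$.

\subsection{Capacity bounds}
Let $s\ge2$ and let $U$ lie in a ball of radius $bs$. Cover $U$ by $C(b)$ balls of
radius $s/2$ centered in $U$, and take the maximum of their cutoff functions. This gives
\begin{equation}\label{e:cov}
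\Cap_p(U,(U^s)^c)\le C(b)s^{\zeta_p}.
\end{equation}
Averaging the cutoff functions of the balls $B(x,4^jr)$ gives
\begin{equation}\label{e:log}
\Cap_Q(B(x,r),B(x,R)^c)\le C(\log(R/r))^{1-Q},\qquad R\ge2r\ge2.
\end{equation}
We say that a set \emph{crosses} $B(x,r)$ if it contains a path from $B(x,r)$ to
$B(x,2r)^c$. There is $\lambda\ge2$ such that, for $r\ge1$,
\begin{equation}\label{e:loew}
\sE_p(f;B(x,\lambda r))\ge cr^{\zeta_p}\quad\text{if $\{f\ge1\}$ and $\{f\le0\}$ both
cross }B(x,r).
\end{equation}
For $(2,\zeta)$ this is the case $s=1$ of \cite[Proposition 3.2]{Mur}, and it is where
$d_f<1+d_w$ is used. For $(Q,0)$, let $\phi$ be the optimal cutoff equal to $1$ on
$B(x,3r)$ and to $0$ outside $B(x,\lambda r-1)$. Then
$c_3\le\sE_Q(f_+\wedge\phi)\le\sE_Q(f;B(x,\lambda r))+\sE_Q(\phi)$ by
$(\mathrm{CLP}(Q))$, and $\sE_Q(\phi)\le c_3/2$ for large $\lambda$ by \eqref{e:log}.

A function $v$ is \emph{$p$-subharmonic} at $x$ if
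$\sum_y\mu(x,y)|v(x)-v(y)|^{p-2}(v(x)-v(y))\le0$. We define $p$-superharmonic and
$p$-harmonic accordingly, and omit $p$ when $p=2$. We use the maximum principle in the
following form. If $v$ is $p$-subharmonic in a finite set $U$, then every $x\in U$ is
joined to $U^c$ by a path on which $v\ge v(x)$. Note that if $T$ is a nodal domain of
$u$, then $|u|1_T$ is subharmonic wherever $u$ is harmonic.

\begin{lemma}\label{l:flux}
Let $r\ge4$ and $F\subset B(o,br)$. Suppose that $v\ge0$ vanishes on $F$, is
subharmonic in $F^{r/2}\setminus F$, and is at most $\eps$ on $F^r$. Then
$\sum_x\mu(x,F)v(x)\le C(b)\eps r^\zeta$.
\end{lemma}
\begin{proof}
Let $\phi$ be the minimizer for $\Cap_2(F,(F^{r/2})^c)$. Then $v\le\eps(1-\phi)$ on
$F^{r/2}$, and $\sum_x\mu(x,F)(1-\phi(x))=\sE_2(\phi)$. Now use \eqref{e:cov}.
\end{proof}

\subsection{Harnack inequalities}
The next lemma is a version of the tentacle argument of \cite{Mur}; for general $p$
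compare \cite{MS}. Put $\Lambda=3\lambda$.

\begin{lemma}\label{l:wh}
Let $r\ge1$ and let $h$ be non-negative and $p$-superharmonic in $B(x,\Lambda r)$. If
$\{h\ge1\}$ crosses $B(x,r)$, then $h\ge c$ on $B(x,r)$.
\end{lemma}
\begin{proof}
Let $\phi$ be the minimizer for $\Cap_p(B(x,\lambda r),B(x,2\lambda r)^c)$ and let
$t>0$. Take energies over $B(x,\Lambda r)$. Superharmonicity and convexity give
$\sE_p(h\vee t\phi)\ge\sE_p(h)$, and edge by edge we have
$\sE_p(h\vee t\phi)+\sE_p(h\wedge t\phi)\le\sE_p(h)+\sE_p(t\phi)$. Hence
$\sE_p(h\wedge t;B(x,\lambda r))\le Ct^pr^{\zeta_p}$. So each function
$f_j=(2^jh-1)_+\wedge1$ has energy at most $Cr^{\zeta_p}$ on $B(x,\lambda r)$.

By $(p_0)$, the values of $h$ at the ends of an edge in this ball are comparable, so
only boundedly many $f_j$ vary on that edge. Thus $f=n^{-1}\sum_{j=1}^nf_j$ has energy
at most $Cn^{1-p}r^{\zeta_p}$ there. If $h\le2^{-n}$ at some point of $B(x,r)$, then
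$\{f=0\}$ crosses $B(x,r)$ by the minimum principle. So does $\{f=1\}$, and
\eqref{e:loew} gives $n\le C$.
\end{proof}

We need three consequences. First, by the maximum principle, a function $h$ that is
non-negative and $p$-harmonic in $B(x,\Lambda r)$ satisfies
\begin{equation}\label{e:ehi}
\max_{B(x,r)}h\le C\min_{B(x,r)}h.
\end{equation}
In particular, bounded harmonic functions on $V$ are constant.

Second, let $v\ge0$ be subharmonic in $B(x,R)$ and vanish on a path from $B(x,s)$ to
$B(x,R)^c$, where $s\ge1$. Apply the lemma to $1-v/\max_{B(x,\Lambda t)}v$ for
$t=s,\Lambda s,\dots$. For some $\kappa>0$ we obtain
\begin{equation}\label{e:decay}
v(x)\le C(s/R)^\kappa\max_{B(x,R)}v.
\end{equation}

Third, let $E,F\subset B(o,R)$ be connected sets whose diameters and mutual distance are
at least $r$. Let $\eta$ be the minimizer for $\Cap_Q(F,E\cup B(o,R)^c)$. Then, for
some $a>0$,
\begin{equation}\label{e:hol}
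|\eta(x)-\eta(y)|\le Cr^{-a}\quad\text{for all edges }\{x,y\}\subset B(o,R/2).
\end{equation}
To see this it suffices to show that
$\osc_{B(x,s)}\eta\le(1-c)\osc_{B(x,\Lambda^2s)}\eta$ for $1\le s\le r/(5\Lambda^2)$.
If $B(x,\Lambda s)$ misses $E\cup F$, this follows from \eqref{e:ehi}. If it meets $F$,
then $F$ crosses $B(x,\Lambda s)$ and $\eta$ is $Q$-superharmonic in $B(x,\Lambda^2s)$,
so Lemma \ref{l:wh} applies to a multiple of $\eta-\min_{B(x,\Lambda^2s)}\eta$. If it
meets $E$, argue in the same way with $-\eta$.

\subsection{Chains}\label{s:chain}
Let $\delta:V\to[0,\infty)$ be $1$-Lipschitz and put $\eps_0=1/(2\Lambda^2)$. Call
$x,y$ \emph{linked} if
\[
d(x,y)\le1\vee\eps_0(\delta(x)\wedge\delta(y)).
\]
A \emph{chain} is a sequence of vertices in which consecutive terms are linked. It is
\emph{taut} if no other two terms are linked. Every chain, and in particular every path,
has a taut subchain with the same endpoints. By volume counting, for all $s>0$,
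\begin{equation}\label{e:taut}
\text{a taut chain has at most $C(b)$ terms $z\in B(x,bs)$ with $\delta(z)\ge s$.}
\end{equation}

\subsection{Planarity and Green functions}
Fix an embedding of $G$ in the plane. A finite connected set $F$ can be contracted to a
vertex along a fixed spanning tree. This puts a cyclic order on the edges leaving $F$.

\begin{lemma}\label{l:alt}
Let $w$ vanish on a finite connected set $F$. Let $x_1,\dots,x_n$ be the outer ends of
$n$ edges leaving $F$, listed in cyclic order. If $w(x_i)w(x_{i+1})<0$ for $1\le i<n$,
where $n\ge2$, then these vertices lie in at least $(n+1)/2$ nodal domains of $w$.
\end{lemma}
\begin{proof}
Form the word whose $i$th letter is the nodal domain of $x_i$. Adjacent letters differ,
and by the Jordan curve theorem there is no subsequence $abab$ with $a\ne b$. Such a word
on $k$ letters has length at most $2k-1$ \cite{DS}.
\end{proof}

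For a finite set $\Omega$, let $G_\Omega$ be the inverse of the matrix $L$ restricted to
$\Omega\times\Omega$, extended by zero. It is symmetric and positive definite on $\Omega$,
and its entries are non-negative and increase with $\Omega$. We use Fomin's identity
\cite{Fom} in the following form (see \cite[Chapter 9]{LL}). For distinct
$x_1,\dots,x_k\in\Omega$ and distinct $y_1,\dots,y_k\in\Omega$,
\begin{equation}\label{e:fomin}
\det\big(G_\Omega(x_i,y_j)\big)=\sum_\pi\operatorname{sgn}(\pi)\sum_\gamma\
\prod_{e\in\gamma}\mu(e)\prod_lG_{\Omega\setminus\{z_1,\dots,z_{l-1}\}}(z_l,z_l).
\end{equation}
Here $\pi$ runs over permutations, and $\gamma$ runs over families of pairwise disjoint
self-avoiding paths $\gamma_i\subset\Omega$ from $x_i$ to $y_{\pi(i)}$. The first product
is over the edges of these paths, and $z_1,z_2,\dots$ lists the vertices of
$\gamma_1,\dots,\gamma_k$ in turn.

Let $E,F$ be disjoint finite connected sets. A \emph{tube} is a finite connected set
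$S\subset V\setminus(E\cup F)$ adjacent to both $E$ and $F$. Its \emph{current} is
\[
J(S)=\sum_{x,y\in S}\mu(x,F)G_S(x,y)\mu(y,E).
\]
The next lemma is a quantitative form of the positivity of minors in planar networks
\cite{CIM,Fom}.

\begin{lemma}\label{l:det}
Let $k$ be odd, and let $S_1,\dots,S_k$ be disjoint tubes in a finite set
$\Omega\subset V\setminus(E\cup F)$. Put
$\mathsf J_{ij}=\sum_{x\in S_i,\,y\in S_j}\mu(x,F)G_\Omega(x,y)\mu(y,E)$. Then
$\det\mathsf J\ge\prod_iJ(S_i)$.
\end{lemma}
\begin{proof}
By multilinearity it suffices to show that
$\det(G_\Omega(x_i,y_j))\ge\prod_iG_{S_i}(x_i,y_i)$ whenever $x_i\in S_i$ is adjacent to
$F$ and $y_i\in S_i$ is adjacent to $E$. Fix an edge from each $x_i$ to $F$ and from each
$y_i$ to $E$, and contract $E$ and $F$. A family $\gamma$ in \eqref{e:fomin} then gives $k$
internally disjoint paths between two vertices of a plane graph. So it matches the edges
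at $F$ with those at $E$ in reversed cyclic order. The identity permutation is realized
inside the tubes. Hence every permutation that occurs is a power of a $k$-cycle, and is even.

All terms of \eqref{e:fomin} are therefore non-negative. Keep those with
$\gamma_i\subset S_i$ for all $i$, and replace $\Omega$ by $S_i$ in the factors that
belong to $\gamma_i$. By the case $k=1$ of \eqref{e:fomin}, the resulting smaller sum
equals $\prod_iG_{S_i}(x_i,y_i)$.
\end{proof}

\section{Proof of the main result}\label{s:proof}
We begin with an estimate of Denjoy--Carleman--Ahlfors type. The use of a power of the
distance to the boundary is borrowed from Ancona's strong barriers \cite{Anc}.

\begin{lemma}\label{l:growth}
There are $A_0,C$ with the following property. Let $k\ge2$, $n\ge1$, $r\ge1$ and
$R\ge A_0r$. Let $v_1,\dots,v_k\ge0$ have pairwise disjoint supports, be subharmonic in
$B(o,R)$, and satisfy $0<\max_{B(o,R)}v_i\le e^n\max_{B(o,r)}v_i$. Then
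\[
k\le C\Big(\frac n{\log(R/r)}\Big)^{Q-1}.
\]
\end{lemma}
\begin{proof}
Let $Z_i$ be the set of vertices joined to $B(o,R)^c$ by a path on which $v_i=0$. The sets
$U_i=B(o,R)\setminus Z_i$ are pairwise disjoint. Indeed, let $i\neq j$ and follow any path
from $x$ to $B(o,R)^c$. If it meets neither support, then $x\in Z_j$. If it meets, say, the
support of $v_i$ first, the maximum principle lets us finish it inside that support, and
again $x\in Z_j$. In the same way, since $k\ge2$, each $Z_i$ meets $B(o,r)$.

Fix $i$ and drop it from the notation. Normalize $\max_{B(o,R)}v=1$. Put $\delta=d(\cdot,Z)$,
$\alpha=\kappa/2$, and $H=v/\delta^\alpha$ off $Z$. Let $b$ be a large constant,
$R'=R/(10b)$ and $A_0=(20b)^2$. Note that $\delta\le2R'$ on $B(o,R')$.

\emph{Step 1: a short chain.} Let $x\in B(o,R')$ with $v(x)>0$. Run the random walk with
transition probabilities $\mu(y,z)/\mu_y$ from $x$, and let $X$ be its first position outside
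\[
W=\{y\in B(x,b\delta(x)):\delta(y)>\delta(x)/b\}.
\]
Either $\delta(X)\le\delta(x)/b$, or the walk has left $B(x,b\delta(x))$ without hitting $Z$.
The second event has probability at most $Cb^{-\kappa}$ by \eqref{e:decay}. So for large $b$,
\[
\bE\,\delta(X)^\alpha\le\big(b^{-\alpha}+Cb^{-\kappa}(b+2)^\alpha\big)\delta(x)^\alpha
\le\tfrac12\delta(x)^\alpha.
\]
Since $v(x)\le\bE\,v(X)$ and $v=0$ on $Z$, some possible value $y\notin Z$ of $X$ has
$H(y)\ge2H(x)$. It lies in $B(o,R/2)$, and by \eqref{e:taut} it is joined to $x$ by a chain
in $W\cup\{y\}$ with at most $C$ terms.

By \eqref{e:decay}, $H\le CR^{-\alpha}$ on $B(o,R/2)\setminus Z$. On the other hand,
$H\ge e^{-n}R^{-\alpha}$ at some $z_0\in B(o,r)$. Iterating from $z_0$, we therefore leave
$B(o,R')$ within $Cn$ rounds. This gives a taut chain $z_0,\dots,z_l$ in $U$ with $l\le Cn$,
in which only $z_l$ lies outside $B(o,R')$.

\emph{Step 2: energy.} Let $Y=(B(o,R')^c)^{R'/2}$ and let $\eta$ be the minimizer for
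$\Cap_Q(B(o,r),Y)$. It does not depend on $i$. As $Y$ misses $B(o,R'/2)$, \eqref{e:log}
gives $\sE_Q(\eta)\le C(\log(R/r))^{1-Q}$.

Suppose that $s=d(z_j,z_{j+1})>1$ and $\eta(z_j)\ne\eta(z_{j+1})$. Then
$s\le\eps_0\delta(z_j)\le R'/36$. The maximum principle joins the vertex with the larger
value to $Z\cap B(o,r)$, by a path on which $\eta$ is at least that value. It joins the other
vertex to a ball of radius $R'/2$ contained in $Y$, by a path on which $\eta$ is at most the
smaller value. So the superlevel set and the sublevel set both cross $B(z_j,s)$, and
\eqref{e:loew} gives
\[
|\eta(z_j)-\eta(z_{j+1})|^Q\le C\sE_Q\big(\eta;B(z_j,\delta(z_j)/2)\big).
\]
These balls lie in $U$ and have bounded overlap by \eqref{e:taut}. The steps with $s=1$ are
distinct edges in $U$. By H\"older's inequality,
\[
1\le l^{Q-1}\sum_j|\eta(z_j)-\eta(z_{j+1})|^Q\le Cn^{Q-1}\sE_Q(\eta;U_i).
\]
Summing over $i$ completes the proof.
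\end{proof}

The next proposition goes in the opposite direction. Its second step uses the stream
function familiar from square tilings \cite{BSST}.

\begin{prop}\label{p:tubes}
For every $b\ge1$ there is $C=C(b)$ with the following property. Let $k\ge2$ and $r\ge Ck^C$.
Let $E,F\subset B(o,br)$ be connected sets whose diameters and mutual distance are at least
$r$. Then there are disjoint tubes $S_1,\dots,S_k\subset B(o,Cr)$ with
\[
\prod_{i=1}^kJ(S_i)\ge\big(e^{-CN_k}r^\zeta\big)^k.
\]
\end{prop}
\begin{proof}
Constants may depend on $b$.

\emph{Step 1: a flow.} Let $R=b'r$ with $b'$ large, and let $\eta$ be as in \eqref{e:hol}.
Then $\sE_Q(\eta)\ge c_b$, and
\[
\theta_0(x,y)=\mu(x,y)|\eta(x)-\eta(y)|^{Q-2}(\eta(x)-\eta(y))/\sE_Q(\eta)
\]
is an acyclic unit flow from $F$ to $E\cup B(o,R)^c$. It satisfies
$\sum_e|\theta_0(e)|^{Q'}\le C$, with $C$ independent of $b'$. Write $\theta_0$ as the mean
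of a random path that follows the direction of the flow. By H\"older's inequality, the
expected variation of a function $\phi$ along this path is at most $C\sE_Q(\phi)^{1/Q}$.
By \eqref{e:log} we can thus fix $b'$ so that the path stays in $B(o,R/2)$ with probability
at least $1/2$. Conditioning on this event gives an acyclic unit flow $\theta$ from $F$ to
$E$ in $B(o,R/2)$ with $|\theta|\le2|\theta_0|$. By \eqref{e:hol},
\begin{equation}\label{e:flow}
\sum_e|\theta(e)|^{Q'}\le C,\qquad\max_e|\theta(e)|\le Cr^{-a(Q-1)}.
\end{equation}

\emph{Step 2: ordered paths.} Take the plane graph induced on $B(o,R)$, contract $E$ and $F$,
and orient the edges so that $\theta\ge0$. The divergence of $\theta$ is an integer at each
vertex. So there is a function $\sigma$ from the faces to $\bR/\bZ$ that increases by
$\theta(e)$ from the right of each edge $e$ to its left. Let $I(e)$ be the closed arc of
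length $\theta(e)$ from the first of these values to the second.

Going around a vertex, these arcs form a loop in $\bR/\bZ$ whose degree is the divergence.
Hence, if $t$ is not a value of $\sigma$, the edges with $t\in I(e)$ form an integer unit flow
from $F$ to $E$. Being acyclic, it is a single path $\gamma_t$. Take $t$ uniform in
$\bR/\bZ$, so that $\bP(e\in\gamma_t)=\theta(e)$.

For $U\subset B(o,R)\setminus(E\cup F)$, let $I(U)$ be the union of $I(e)$ over the edges with
an end in $U$. Consecutive edges at a vertex share a face. Therefore
\begin{equation}\label{e:arc}
\text{if $U$ is connected, then $I(U)$ is an arc of length $\bP(\gamma_t\cap U\ne\emptyset)$.}
\end{equation}

\emph{Step 3: counting.} Call a ball \emph{heavy} if $\gamma_t$ meets it with probability at
least $1/(2k)$. Let $\delta(x)$ be the largest integer $s\le r/10$ for which $B(x,s)$ is not
heavy. By \eqref{e:flow} and $r\ge Ck^C$, we may assume that $\delta\ge s_0$ everywhere, where
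$s_0$ is a constant as large as we need. The function $\delta$ is $1$-Lipschitz. Let $n(t)$ be
the largest number of terms of a taut chain whose terms lie on $\gamma_t$. We claim that
\begin{equation}\label{e:length}
\bE\,n(t)\le CN_k.
\end{equation}

Let $X_j=\{x:B(x,2^j)\text{ is heavy}\}$. These sets increase with $j$ and are empty for
$2^j\le s_0$. For $2^j\le r/10$, let $P_j$ be a maximal subset of $X_j$ whose points are more
than $2^j$ apart. Let $n_0$ be twice a bound for the overlap of the balls $B(x,3\cdot2^j)$,
$x\in P_j$, and fix $j_0$ with $2^{j_0}\ge100n_0$. Call $x\in P_j$ \emph{crowded} if
$B(x,3\cdot2^j)$ contains at least $n_0$ points of $P_{j-j_0}$. At most $|P_{j-j_0}|/2$ points
of $P_j$ are crowded.

Let $x\in P_j$ be uncrowded and put $s=2^j$. Then $X_{j-j_0}\cap B(x,2s)$ is covered by fewer
than $n_0$ balls of radius $2^{-j_0}s$. So there is an interval
$[\rho,\rho+s/(2n_0)]\subset[s,2s]$ for which the shell
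\[
Y_{x,j}=\{y:\rho\le d(x,y)\le\rho+s/(2n_0)\}
\]
misses $X_{j-j_0}$. By \eqref{e:cov} there is a function of $Q$-energy at most $C$ that equals
$1$ on $B(x,s)$, vanishes off $B(x,2s)$, and varies only on edges in this shell. Every
$\gamma_t$ leaves $B(x,2s)$, since its diameter is at least $r$. As $B(x,s)$ is heavy,
H\"older's inequality gives
\[
\frac1{2k}\le C\Big(\sum_{e\subset Y_{x,j}}\theta(e)^{Q'}\Big)^{1/Q'}.
\]
The shells have bounded overlap, because $Y_{x,j}\subset X_{j+2}\setminus X_{j-j_0}$. By
\eqref{e:flow} there are at most $Ck^{Q'}$ uncrowded pairs $(x,j)$. Thus
$\sum_j|P_j|\le Ck^{Q'}+\frac12\sum_j|P_j|$, and so $\sum_j|P_j|\le Ck^{Q'}$.

If $2^{j-1}\le\delta(z)<2^j\le r/10$, then $z\in X_j$. So $z$ lies in one of the sets
\[
\{y\in B(x,2^j):\delta(y)\ge2^{j-1}\},\qquad x\in P_j.
\]
Each such set is covered by $C$ balls that are not heavy, and is therefore met by $\gamma_t$
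with probability at most $C/k$. By \eqref{e:taut}, it contains at most $C$ terms of a taut
chain, and at most $C$ terms have $\delta\ge r/20$. Hence $\bE\,n(t)\le Ck^{Q'-1}+C$, which is
\eqref{e:length}.

\emph{Step 4: the tubes.} By \eqref{e:length} we can choose $t$ so that no $t_i=t+i/k$ is a
value of $\sigma$ and $\sum_{i=1}^kn(t_i)\le CkN_k$. For an interior vertex $x$ of
$\gamma_{t_i}$, let $U_x$ be the component of $B(x,\delta(x))\setminus(E\cup F)$ containing $x$.
Let $S_i$ be the union of these sets $U_x$; it is a tube. By \eqref{e:arc}, $I(U_x)$ is an arc
of length less than $1/(2k)$ that contains $t_i$. So the sets $I(S_i)$ are pairwise disjoint,
and hence so are the $S_i$. It remains to prove, for $S=S_i$ and $n=n(t_i)$, that
\begin{equation}\label{e:cur}
J(S)\ge e^{-Cn}r^\zeta.
\end{equation}

Let $\phi=G_S\mu(\cdot,F)$ and $\psi=G_S\mu(\cdot,E)$ be the probabilities that the walk leaves
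$S$ into $F$ and into $E$. Call $x$ \emph{near} a set if its distance from the set is at most
$\delta(x)/\Lambda$. Choose a subpath of the interior of $\gamma_{t_i}$ from a vertex $z$ near
$F$ to a vertex $z'$ near $E$, no other vertex of which is near $E\cup F$. Apply Lemma
\ref{l:wh} to the probability of hitting $F$ before leaving $B(z,\delta(z))$. Since this ball
misses $E$, we get $\phi(z)\ge c$. Likewise $\psi(z')\ge c$.

Since $\delta\ge s_0$, every vertex $x$ of the subpath has $B(x,\delta(x)/(2\Lambda)+1)\subset S$.
Take a taut subchain of the subpath. By \eqref{e:ehi}, $\phi,\psi\ge e^{-Cn}$ on
$B(x,\eps_0\delta(x))$ for each of its terms $x$. Since $d(z,z')\ge r/2$, one of these balls, say
$B_*$, has radius at least $r/(2n)$. Let $\omega\ge0$ be the equilibrium measure of $B_*$ in $S$.
Then $\psi\ge e^{-Cn}G_S\omega$ on $S$ by the minimum principle, and therefore
\[
J(S)=\sum_{x\in S}\mu(x,F)\psi(x)\ge e^{-Cn}\sum_x\phi(x)\omega(x)\ge e^{-2Cn}\Cap_2(B_*,S^c).
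\]
As $S\subset B(o,R)$, the Poincar\'e inequality on $B(o,3R)$ gives
$\Cap_2(B_*,S^c)\ge c\mu(B_*)r^{-d_w}\ge cn^{-d_f}r^\zeta$. This proves \eqref{e:cur}.
\end{proof}

We come to the main step. If a harmonic function is too small on a ball or on a nodal domain,
then a small perturbation of it has many nodal domains.

\begin{prop}\label{p:pert}
There are $A_1,C_1,C$ with the following property. Let $k\ge1$ and $s\ge Ck^C$. Let $u$ be
harmonic in $B(o,A_1s)$ and let $D\supset B(o,A_1s)$ be finite. Let $0<m\le M(2s)$ and
$\eps=e^{-C_1N_k}m$. Suppose that
\begin{enumerate}[\rm(i)]
\item $M(s)\le\eps$, or
\item some nodal domain $T$ of $u$ meets $B(o,2s)$, and $|u|\le\eps$ on $T\cap B(o,4s)$.
\end{enumerate}
Then there is a function $w$ such that $|w-u|\le m$, $w=u$ off $D$, and $w-u$ is harmonic in
$D\setminus B(o,4s)$. Moreover, $w$ has $k$ distinct nodal domains $T_i$ such that
$\max_{T_i\cap B(o,4s)}|w|\ge\eps$ and $|w|1_{T_i}$ is subharmonic at every vertex of $D$ at
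which $u$ is harmonic.
\end{prop}
\begin{proof}
Put $r=s/10$. By the maximum principle, $B(o,3s+1)$ contains a path $E_0$ of diameter at least
$s$ on which $u$ has constant sign and $|u|\ge m$. Let $F$ be a path from a vertex $z$, stopped
on reaching distance $\lceil r\rceil$ from $z$. In case (i) take $z=o$. In case (ii) take
$z\in T\cap B(o,2s)$ and $F\subset T$, as the maximum principle allows; after changing the sign
of $u$, assume that $u>0$ on $T$. Some vertex of $E_0$ is at distance at least $s/2$ from $z$.
So $E_0$ has a subpath $E$ of diameter at least $r$ with $d(E,F)\ge r$.

Put $n=4k+1$. Take $n$ tubes $S_i$ from Proposition \ref{p:tubes} with $b=40$, and choose
$A_1\ge4$ so that they lie in $B(o,A_1s)$. Define $\mathsf J$ as in Lemma \ref{l:det}, with
$\Omega=D\setminus(E\cup F)$. No constant below depends on $D$.

\emph{Step 1: prescribing currents.} Lemma \ref{l:flux}, applied to $G_\Omega\mu(\cdot,E)\le1$,
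gives $\sum_{i,j}\mathsf J_{ij}\le C'r^\zeta$. So all minors of the non-negative matrix
$\mathsf J/(C'r^\zeta)$ have absolute value at most $1$. By Lemma \ref{l:det}, its determinant
is at least $e^{-C''nN_k}$.

As long as the inverse of this matrix has an entry of absolute value greater than $e^{2C''N_k}$,
delete the row and column of the corresponding cofactor. By Cramer's rule, each deletion
multiplies the absolute value of the determinant by more than $e^{2C''N_k}$. So there are at
most $n/2$ deletions. We are left with a square submatrix, with a set $I$ of at least $2k+1$
rows, whose inverse has entries bounded by $e^{2C''N_k}$.

Among the edges from $F$ to the tubes, those that enter a given $S_i$ form a cyclic interval.
Otherwise a cycle in $F\cup S_i$ would separate two vertices of the connected set
$E\cup\bigcup_{j\ne i}S_j$. So the tubes are cyclically ordered around $F$. List $I$ in this
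order, and let $\xi_i=\pm1$ alternate along the list. Since $n\le e^{CN_k}$, we can find
$\beta_1,\dots,\beta_n\in[-1,1]$ with
\[
\sum_j\mathsf J_{ij}\beta_j=\xi_i\tau\quad(i\in I),\qquad\text{where }\tau=e^{-C_0N_k}r^\zeta
\]
and $C_0$ is a constant. Put $\beta=\sum_j\beta_j1_{S_j}$ and $g=G_\Omega(\beta\,\mu(\cdot,E))$.
Then $|g|\le1$ and
\begin{equation}\label{e:g}
\sum_{x\in S_i}\mu(x,F)g(x)=\xi_i\tau\qquad(i\in I).
\end{equation}

\emph{Step 2: the current of $u$ is small.} Let $h$ equal $u$ on $F$, vanish off $D$, and be
harmonic in $D\setminus F$. Then $|h|\le\eps$. We claim that $\tilde u=u-h$ satisfies
\begin{equation}\label{e:small}
\sum_x\mu(x,F)|\tilde u(x)|\le C\eps r^\zeta.
\end{equation}
In case (i), apply Lemma \ref{l:flux} to $|\tilde u|$. In case (ii) we have $h\ge0$, so
$\tilde u\le0$ at all neighbours of $T$ outside $T$. Hence Lemma \ref{l:flux} applies to
$\tilde u_+1_T$ and gives $\sum_x\mu(x,F)\tilde u_+(x)\le C\eps r^\zeta$. The negative part
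contributes no more than the positive part, because
\[
\sum_x\mu(x,F)\tilde u(x)=-\sum_{x\in F}L\tilde u(x)=\sum_{x\in D}Lh(x)
=\sum_{x\in D}\mu(x,D^c)h(x)\ge0.
\]

\emph{Step 3: nodal domains.} Put $w=\tilde u+mg/2$. We take $C_1$ large, so that in particular
$\eps\le m/4$. Then $w=0$ on $F$, and the assertions about $w-u$ are clear. If $u$ is harmonic
at $x\in\Omega$, then
\[
\mu_xw(x)=\sum_{y\notin E}\mu(x,y)w(y)+\sum_{y\in E}\mu(x,y)\big(\tilde u(y)+m\beta(x)/2\big).
\]
Both $w|_E$ and the brackets in the last sum have the sign of $u|_E$. Let $T'$ be a nodal domain
of $w$ that does not contain $E$. Then either $T'$ is not adjacent to $E$, or its sign is opposite
to that of $u|_E$. In both cases the formula shows that $|w|1_{T'}$ is subharmonic at every vertex
of $D$ at which $u$ is harmonic.

Call such a $T'$ \emph{small} if $|w|\le\eps$ on $T'\cap F^r$. Apply Lemma \ref{l:flux} to the
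sum of $|w|1_{T'}$ over all small $T'$. It shows that they contribute at most $C\eps r^\zeta$ to
$\sum_x\mu(x,F)|w(x)|$. On the other hand, by \eqref{e:g} and \eqref{e:small},
\[
\xi_i\sum_{x\in S_i}\mu(x,F)w(x)\ge m\tau/2-C\eps r^\zeta\qquad(i\in I).
\]
If $C_1$ is large enough, it follows that each $S_i$, $i\in I$, contains a neighbour $x_i$ of $F$
with $\xi_iw(x_i)>0$ whose nodal domain is not small. By Lemma \ref{l:alt}, the $x_i$ lie in at
least $k+1$ nodal domains. At most one of these contains $E$, and the others are as required.
\end{proof}

\begin{prop}\label{p:one}
There are $A_2,C$ with the following property. Let $N\ge1$ and $s\ge CN^C$, and let $u$ be
harmonic in $B(o,A_2s)$ with $0<M(A_2s)\le e^NM(2s)$. Then $M(s)\ge e^{-CN}M(2s)$, and at most
$CN^{Q-1}$ nodal domains of $u$ meet $B(o,2s)$.
\end{prop}
\begin{proof}
Let $k=\lceil N^{Q-1}\rceil+1$, so that $N\le N_k\le CN$. Let $m=M(2s)$ and $D=B(o,A_2s)$, where
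$A_2\ge A_1\vee4A_0$. Suppose that (i) or (ii) of Proposition \ref{p:pert} holds. The functions
$|w|1_{T_i}$ are at most $e^{2N}m$ on $D$, and they reach $e^{-C_1N_k}m$ on $B(o,4s)$. Lemma
\ref{l:growth} gives
\[
k\le C\Big(\frac{(C_1+2)N_k}{\log(A_2/4)}\Big)^{Q-1}=C\Big(\frac{C_1+2}{\log(A_2/4)}\Big)^{Q-1}k.
\]
This is false if $A_2$ is a large enough constant. So (i) and (ii) both fail.

The failure of (i) is the first assertion. The failure of (ii) says that every nodal domain $T$
meeting $B(o,2s)$ has $\max_{T\cap B(o,4s)}|u|\ge e^{-CN}M(A_2s)$. Lemma \ref{l:growth}, applied
to the functions $|u|1_T$, gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $A=A_2+1$. Part (b) follows from Proposition \ref{p:one} with $s=r/2$.

(a) Fix $\vartheta\in(0,1)$. Any $x\in B(o,r)$ is reached from a maximum point of $|u|$ on $B(o,r)$
in $C(\vartheta)$ steps of length at most $\vartheta r$ inside $B(o,r)$. Apply Proposition
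\ref{p:one} with $s=\vartheta r$ at each of these centers in turn. For $r\ge C(\vartheta)N^C$ we get
\begin{equation}\label{e:spread}
\max_{B(x,\vartheta r)}|u|\ge e^{-C_2N}M(Ar)\qquad\text{for all }x\in B(o,r),
\end{equation}
where $C_2=C_2(\vartheta)$. We take $\vartheta=1/(4A_2)$. This proves (a) for $s\ge r/8$.

Let $s<r/8$; we may assume that $M(2s)>0$. Put $m=\frac12e^{-C_2N}M(2s)$ and $D=B(o,Ar)$. Suppose
that $s\ge Ck^C$ and $M(s)\le e^{-C_1N_k}m$, and take $w$ from Proposition \ref{p:pert}. By the
maximum principle, its $k$ nodal domains $T_i$ all meet the sphere
$\Sigma=\{x:d(o,x)=\lfloor r\rfloor\}$. For $x\in\Sigma$, the function $w$ is harmonic and bounded
by $2M(Ar)$ in $B(x,r/4)$, and by \eqref{e:spread},
\[
\max_{B(x,\vartheta r)}|w|\ge\tfrac12e^{-C_2N}M(Ar).
\]
So by Proposition \ref{p:one}, at most $CN^{Q-1}$ nodal domains of $w$ meet $B(x,2\vartheta r)$.
Boundedly many such balls cover $\Sigma$. Hence $k\le C_3N^{Q-1}$, with $C_3$ independent of $k$
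and $s$. Choosing $k=\lfloor C_3N^{Q-1}\rfloor+1$, we conclude that
$M(s)>e^{-C_1N_k}m\ge e^{-CN}M(2s)$ whenever $s\ge CN^C$.

(c) \emph{Upper bound.} Let $W\subset\sH^N$ be a subspace of finite dimension $n\ge3$. Let $F$ be a
ball such that restriction to $F$ is injective on $W$. For $u\in W$, let $h(x)$ be the expected value
of $u$ at the first visit to $F$ of the walk started at $x$, counted as $0$ if there is no visit.
Put $\tilde u=u-h$. If $\tilde u=0$ on $F^1$, then $\tilde u$ is harmonic in $V$. Then $h$ is bounded
and harmonic, hence constant, and so $u$ is constant on $F$. Thus the linear map
$u\mapsto\tilde u|_{F^1\setminus F}$ has rank at least $n-1$.

We can therefore prescribe the values of $\tilde u$ at some $n-1$ neighbours of $F$. By Lemma
\ref{l:alt}, some $\tilde u$ has at least $n/2$ nodal domains $T$ that meet $F^1$. The functions
$|\tilde u|1_T$ are subharmonic in $V$ and are $O(R^N)$ on $B(o,R)$. Letting $R\to\infty$ in Lemma
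\ref{l:growth} gives $n\le CN^{Q-1}$.

\emph{Lower bound.} Fix an odd $k\ge3$ and let $R$ be large. On a geodesic ray from $o$, take
segments $F$ and $E$ of length $\lceil R/4\rceil$ that start at distances $0$ and
$\lceil A_1R\rceil+2$ from $o$. Take $k$ tubes $S_j$ from Proposition \ref{p:tubes}. Let $D$ be a
ball about $o$ that contains the tubes and $E^1$, and put $\Omega=D\setminus(E\cup F)$. By Lemma
\ref{l:det}, the $k$ functions $G_\Omega(1_{S_j}\mu(\cdot,E))$ are linearly independent on $F^1$.

Any $g$ in their span vanishes on $F$ and satisfies
\[
g=G_D(1_FLg)+G_D(1_{E^1}Lg).
\]
Suppose that the second term vanishes on $F^1$. Then the first vanishes on $F$, so $1_FLg=0$ because
$G_D$ is positive definite. Hence $g=0$ on $F^1$, and so $g=0$. It follows that there are
$y_1,\dots,y_k\in E^1$ for which the functions $G_D(\cdot,y_j)$ are linearly independent on $B(o,R)$.
Let $W_R$ be their span. Its elements are harmonic in $B(o,A_1R)$.

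Put $s_k=C(k+1)^C$. We claim that
\begin{equation}\label{e:WR}
M(2s)\le e^{C_1N_{k+1}}M(s)\qquad\text{for all }u\in W_R\text{ and }s_k\le s\le R.
\end{equation}
Otherwise Proposition \ref{p:pert} gives $k+1$ non-zero functions $|w|1_{T_i}$ with disjoint supports
that vanish off $D$ and are subharmonic in $D\setminus\{y_1,\dots,y_k\}$. By the maximum principle each
support contains some $y_j$, which is impossible.

By \eqref{e:WR}, restriction to $B(o,s_k)$ is injective on $W_R$. Choose a basis of $W_R$ that is
orthonormal in $\ell^2(B(o,s_k))$. By \eqref{e:WR} again, along a sequence $R\to\infty$ these bases
converge pointwise to $k$ linearly independent elements of $\sH^{CN_k}$. Since $\sH^N$ always contains
the constants, the lower bound follows for all $N\ge1$.
\end{proof}

\begin{remark}\label{r:sharp}
The bound in Theorem \ref{t:main}(b) is sharp. For large $N$, part (c) and its proof give an
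unbounded $u\in\sH^N$ for which $\tilde u$ has at least $cN^{Q-1}$ unbounded nodal domains. There are
arbitrarily large $r$ with $M(Ar)\le A^{N+1}M(r)$. For such $r$, cover $\Sigma$ by boundedly many balls
$B(x,\vartheta r)$ with $x\in\Sigma$ and $\vartheta=1/(4A)$. Since $u-\tilde u$ is bounded,
\eqref{e:spread} shows that $\tilde u$ satisfies the hypothesis of (b) on each of these balls, with $CN$
in place of $N$. One of the balls meets at least $cN^{Q-1}$ nodal domains.
\end{remark}

\section{The Sierpi\'nski carpet}\label{s:carpet}
Let $\bG$ be the graph whose vertices are the cells of side $1$ in $\bigcup_n3^nK$, with an edge of
conductance $1$ between cells that share a side. It is a subgraph of $\bZ^2$, and its graph distance is
comparable to the Euclidean distance. It satisfies sub-Gaussian heat kernel estimates with
$d_f=\log8/\log3<2<d_w$ \cite{BB99}, and hence $(\mathrm{PI}(d_w))$ and $(\Cap(d_w)_\le)$ \cite{BB04}.

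The carpet has the combinatorial Loewner property \cite[Theorem 4.1]{BK}, and the exponent is its
Ahlfors regular conformal dimension $Q$ by \cite[Corollary 3.7]{BK} and \cite{Car}. Combinatorial
moduli on the cells of a given level are comparable to capacities on the graph of these cells (see
\cite{MS}), so $\bG$ satisfies $(\mathrm{CLP}(Q))$. Thus Theorem \ref{t:main} applies to $\bG$ with
any conductances in $[1/4,4]$, with uniform constants.

Let $V_n$ be the set of cells of $K$ of side $3^{-n}$. We regard functions on $V_n$ as elements of
$L^2(K,\nu)$, and put $L_nf(x)=3^{nd_w}\sum_y(f(x)-f(y))$, the sum being over the cells $y\in V_n$ that
share a side with $x$. The next lemma is a standard consequence of the uniqueness theorem of Barlow,
Bass, Kumagai and Teplyaev. We recall the argument.

\begin{lemma}\label{l:limit}
There are $c_0>0$ and a subsequence along which the kernels $g_n$ of $(1+c_0L_n)^{-1}$ with respect to
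$\nu$ converge uniformly to the kernel $g$ of $(1-\Delta)^{-1}$.
\end{lemma}
\begin{proof}
For a cell $S$, let $\varphi_S:K\to S$ be the map that folds $K$ onto $S$ by reflections in the grid
lines. By \cite[Theorem 1.2, Definition 2.15 and Proposition 2.21]{BBKT}, a non-zero, local, regular,
conservative Dirichlet form $\sE'$ on $L^2(K,\nu)$ is a multiple of $\sE$ if the following hold for the
cells $S$ of each level:
\begin{enumerate}[(1)]
\item the maps $f\mapsto f\circ\varphi_S$ preserve the domain of $\sE'$;
\item the forms $f\mapsto\sE'(f\circ\varphi_S,f\circ\varphi_S)$ on these cells are carried to one another
by all isometries between the cells;
\item the semigroup commutes with the average of the maps in (1), which is the orthogonal projection onto
their common range.
\end{enumerate}
The walk generated by $-L_n$ is obtained by folding a continuous time walk on $3^{-n}\bG$ onto $K$. So its
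heat kernel satisfies sub-Gaussian bounds and H\"older estimates uniformly in $n$, and is at most
$C(1\vee t^{-d_f/d_w})$. Along a subsequence, these kernels converge to a conservative heat kernel on $K$
with the same bounds. Its Dirichlet form $\sE'$ is local and regular, and its domain is the Besov space
determined by $d_f$ and $d_w$ \cite{GHL}, which is $\sF$. This gives (1).

For large $n$, composition with $\varphi_S$ intertwines $L_n$ with the analogous operator on the cells in
$S$. These operators on the cells $S$ are carried to one another by isometries. Both facts pass to the
limit semigroups, and they give (2) and (3). So $\sE=c_0\sE'$ for some $c_0>0$. The resolvent kernels
converge uniformly because $d_f<d_w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:carpet}]
We work along the subsequence of Lemma \ref{l:limit} and absorb $c_0$ into $L_n$. We choose $A$ large and
then $c$ small. By symmetry we may assume that $x\in[0,1/2]^2$. Let $B'=B_K(x,Ar/2)$, and let $\Omega_n$ be
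the set of cells of $V_n$ contained in $B'$. These cells have the same neighbours in $V_n$ as in $3^{-n}\bG$.

\emph{Approximation.} Take $\bar u\in\sF$ equal to $u$ near the closure of $B'$. Put $f=(1-q)u1_{B'}$ and
$h=\bar u-(1-\Delta)^{-1}f$. In the Hilbert space $\sF$, with inner product
$\sE+\langle\cdot,\cdot\rangle_{L^2}$, the function $h$ is orthogonal to all functions that vanish off $B'$.
Since $g$ is the reproducing kernel of this space, $h$ lies in the closed span of $\{g(\cdot,y):y\notin B'\}$.
Convergence in $\sF$ implies uniform convergence. So by Lemma \ref{l:limit} there are functions $h_n\to h$
uniformly with $(1+L_n)h_n=0$ on $\Omega_n$.

Let $f_n,q_n$ be the cell averages of $f,q$, and put $u_n^0=h_n+(1+L_n)^{-1}f_n$. Then $u_n^0\to\bar u$
uniformly, and
\[
(L_n+q_n)u_n^0=f_n-(1-q_n)u_n^0\to0\quad\text{uniformly on }\Omega_n.
\]
Mean exit times from $\Omega_n$ are at most $C(Ar)^{d_w}\le\frac14(1+\|q\|_\infty)^{-1}$. By a Neumann series,
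$L_n+q_n$ with zero boundary values on $\Omega_n$ has an inverse of $\ell^\infty$ norm at most
$\frac13(1+\|q\|_\infty)^{-1}$. We can therefore correct $u_n^0$ to functions $u_n\to\bar u$ with
$(L_n+q_n)u_n=0$ on $\Omega_n$. We also get solutions $\phi_n$ of the same equation with $\phi_n=1$ off
$\Omega_n$ and $\frac23\le\phi_n\le\frac43$. The quotient $u_n/\phi_n$ is harmonic in $\Omega_n$ for the
conductances $\phi_n(y)\phi_n(z)$.

\emph{Passing to the limit.} Let $o_n$ be a cell containing $x$. There is $b$ such that, for each $t>0$ and all
large $n$, the graph ball $B(o_n,3^nbt)$ contains every cell meeting $B_K(x,t)$, and the cells of
$B(o_n,3^nt/b)$ lie within distance $t$ of $x$. If $A$ is large, Theorem \ref{t:main} applies to $u_n/\phi_n$
for large $n$, with radius $2b3^nr$ and with $N+1$ in place of $N$. For fixed $s\le r$, we have $3^ns/b\ge CN^C$
for large $n$. A bounded number of applications of Theorem \ref{t:main}(a) leads from radius $3^ns/b$ to radius
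$2b3^ns$. Letting $n\to\infty$ gives \eqref{e:cdoub}.

Suppose that $k$ components of $\{u>0\}$ meet $B_K(x,r)$. Fix a small $t>0$. For large $n$, we have $u>0$ on every
cell of $\Omega_n$, or adjacent to it, on which $u_n/\phi_n>t$. So $u_n/\phi_n-t$, extended by zero beyond these
cells, has at least $k$ nodal domains meeting $B(o_n,2b3^nr)$. Theorem \ref{t:main}(b) gives $k\le CN^{Q-1}$. The
same applies to $-u$.

\emph{Consequences.} (a) Let $r$ be as in the theorem, with the closure of $B_K(x,Ar)$ contained in $U$. By
\eqref{e:cdoub}, either $u=0$ on $B_K(x,r)$, or $\sup_{B_K(x,s)}|u|$ is bounded below by a power of $s$ for small
$s$. The radius $r$ can be chosen locally uniformly in $x$. So the set of points at which $u$ vanishes to infinite
order is both open and closed in $U$.

(b) Let $x$ range over a compact subset of $U$, and fix a small $r$. By (a) and compactness,
$\sup_{B_K(x,r)}|u-u(x)|$ is bounded below. So \eqref{e:cdoub} holds for $u-u(x)$ with a uniform $N$. We also have
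the standard bounds
\[
cs^{d_f-d_w}\Big(\osc_{B_K(x,cs)}u\Big)^2\le\Gamma(u,u)(B_K(x,s))\le Cs^{d_f-d_w}\Big(\osc_{B_K(x,2s)}u\Big)^2.
\]
The first follows from the Poincar\'e inequality on $K$ since $d_f<d_w$, and the second from Caccioppoli's
inequality and the capacity upper bound. Together with \eqref{e:cdoub}, they give
$0<\Gamma(u,u)(B_K(x,2s))\le C\,\Gamma(u,u)(B_K(x,s))$ for all small $s$, where $C$ depends on $u$ and on the
compact set.
\end{proof}

\end{document}
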